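\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ES}{\mathrm{ES}}
\newcommand{\ul}{\mathrm{ul}}

\title{On smooth mean curvature flow translators with prescribed ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S\subset\RR^n$ be a closed embedded self-shrinker of index $I$. Sun and Wang found an $I$-parameter family of translators asymptotic to $S\times\RR$, possibly singular when $n\ge7$. We construct, in every dimension, two $I$-parameter families of smooth complete embedded translators asymptotic to $S\times\RR$. They are diffeomorphic to the two components of $\Sp^n\setminus S$, and each member is the only translator with its end. We also prove that a multiplicity one tangent flow $S\times\RR$ at $-\infty$ is unique, and we parametrize all the corresponding ends by ancient flows, with no assumption on the rate of convergence. As an application, fattening occurs for every closed embedded self-shrinker in $\RR^3$ other than the round sphere.
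\end{abstract}
\maketitle

\section{Introduction}

A hypersurface $\Sigma\subset\RR^{n+1}=\RR^n_x\times\RR_z$, $n\ge2$, is a \textbf{translator} if $\vec H_\Sigma=\partial_z^\perp$. This means that $\{\Sigma+t\partial_z\}$ moves by mean curvature, or equivalently that $\Sigma$ is critical for Ilmanen's functional
\[
\cI[\Sigma]=\int_\Sigma e^z\,d\mathcal H^n .
\]
If $\Sigma$ has finite entropy, each of its tangent flows at $-\infty$ is the product of a \textbf{self-shrinker} with the $z$-axis. Ilmanen \cite[Appendix J]{Ilm} asked when this correspondence is one-to-one.

When the shrinker is a round sphere, the translator is a bowl soliton \cite{Her,CHHW}. More generally, ancient flows asymptotic to round cylinders are classified in \cite{BL}. For other shrinkers, the closest earlier work is that of Sun and Wang \cite{SW}. Given a closed embedded self-shrinker $S\subset\RR^n$ of \textbf{index} $I$, they construct an $I$-parameter family of complete translators with tangent flow $S\times\RR$. Their translators minimize $\cI$, and for $n\ge7$ they may have a singular set of dimension up to $n-7$.

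Our main theorem gives smooth translators in all dimensions and determines their topology. Let $D_-$ and $D_+$ be the components of the complement of $S$ in $\Sp^n=\RR^n\cup\{\infty\}$, with $\infty\in D_+$.

\begin{Thm}\label{T:main}
Let $n\ge2$, and let $S\subset\RR^n$ be a closed smooth embedded self-shrinker of index $I$. For each sign there is a continuous $I$-parameter family of distinct, smooth, complete, properly embedded translators in $\RR^{n+1}$, diffeomorphic to $D_\pm$, whose unique tangent flow at $-\infty$ is $S\times\RR$ with multiplicity one.

Each member minimizes $\cI$. No other translator of finite entropy, smooth or singular, is exponentially asymptotic to it.
\end{Thm}

\subsection{Translating ends}
A \textbf{simple end} is a solution of the translator equation of the form
\[
\ES[u]=\{(\sqrt z\,(q+u(q,z)\nu_q),z):\ q\in S,\ z\ge z_0\},
\]
where $\nu$ is the outward normal of $S$ and $u\to0$ as $z\to\infty$; see Definition \ref{D:end}. It is \textbf{pl-simple} if $u$ decays polynomially. Two ends are \textbf{equivalent} if they differ by $O(e^{-z/2})$. The ends constructed in \cite{SW} are, up to equivalence, exactly the pl-simple ones. We remove the decay assumption in two steps.

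\begin{Thm}\label{T:unique}
Let $\Sigma$ be a possibly singular translator of finite entropy. Suppose that one of its tangent flows at $-\infty$ is $S\times\RR$ with multiplicity one. Then this is its only tangent flow at $-\infty$, and outside a compact set $\Sigma$ is a simple end. If $S$ is integrable, every simple end is pl-simple.
\end{Thm}

Here $S$ is \textbf{integrable} if every Jacobi field on $S$ is tangent to a path of self-shrinkers. The theorem proves the closed case of the conjecture at the end of \cite[Section 2]{SW}, and it confirms the expectation in \cite[Remark 3.5]{SW}. The proof uses Simon's method \cite{Sim}, which was applied to compact tangent flows by Schulze \cite{Sch} and to forced flows by Hirsch and Zhu \cite{HZ}.

Let $\cW$ be the local unstable set of $S$. It consists of the small rescaled mean curvature flows $v(q,\tau)$, $\tau\le0$, written as graphs over $S$, that tend to $0$ as $\tau\to-\infty$ (see Section \ref{S:moduli}). This set is finite-dimensional and contains the $I$-dimensional ball of exponentially decaying flows of Choi and Mantoulidis \cite{CM}.

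\begin{Thm}\label{T:ends}
There are $R_0,C,\gamma_0>0$ such that for every $R\ge R_0$ there is a continuous family $\{u_{v,R}\}_{v\in\cW}$ of simple ends, defined for $z\ge eR$, with the following properties.
\begin{enumerate}[(i)]
\item $|u_{v,R}(q,z)-v(q,\log(R/z))|\le CR^{-1}(R/z)^{\gamma_0}$.
\item Different $v$ give inequivalent ends.
\item Every simple end is, for each sufficiently large $R$, equivalent to some $u_{v,R}$.
\end{enumerate}
\end{Thm}

By \cite[Theorem 4.1]{SW}, each of these ends belongs to a complete minimizing translator. Hence Theorems \ref{T:unique} and \ref{T:ends} classify the ends of all finite entropy translators asymptotic to $S\times\RR$ with multiplicity one. In particular, the ends of \cite{SW} are exhaustive if and only if every $v\in\cW$ decays exponentially.

\subsection{Complete translators}
Theorem \ref{T:main} follows from a criterion, Theorem \ref{T:smooth}. If the rescaled slices of an end move strictly to one side at some large height $R$, then that end belongs to exactly one translator. This translator is smooth, and below height $R$ it is transverse to the parabolic dilations $(x,z)\mapsto(\lambda x,\lambda^2z)$.

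Comparison with dilated copies is a familiar tool for minimal hypersurfaces \cite{HS} and for star-shaped or shrinker mean convex flows \cite{Smo,CIMW,CCMS}. The difficulty here is that parabolic dilations do not preserve the translator equation: in spacetime they change the speed. The main new ingredient is an avoidance principle for translators of nearby speeds, Lemma \ref{L:avoid}, which needs no regularity.

\subsection{Fattening phenomena}
Sun and Wang attach to each pl-simple end $w$ a line of one-sided deformations $\varpi(a)[w]$, $a\in\RR$. An end \textbf{fattens} if it belongs to more than one minimizing translator. They show that this happens for an end over the Angenent torus.

\begin{Thm}\label{T:fat}
Let $w$ be a pl-simple end over $S$.
\begin{enumerate}[(i)]
\item There is $a_0$ such that for $\pm a\ge a_0$ exactly one translator has the end $\varpi(a)[w]$. It is smooth and diffeomorphic to $D_\pm$.
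\item If $S$ is not a homology sphere, then for some $a$ the end $\varpi(a)[w]$ either fattens or belongs to a singular minimizing translator. In particular, it fattens if $n\le6$.
\end{enumerate}
\end{Thm}

By Brendle's theorem \cite{Bre}, part (ii) applies to every closed embedded self-shrinker in $\RR^3$ except the round sphere. It also shows that smoothness and uniqueness cannot in general both hold for all ends. We do not know whether, for $n\ge7$, \emph{every} end belongs to some smooth translator.

\subsection{Organization of the paper}
Section \ref{S:pre} collects known facts and a barrier estimate. Theorems \ref{T:unique} and \ref{T:ends} are proved in Section \ref{S:ends}, Theorem \ref{T:main} in Section \ref{S:complete}, and Theorem \ref{T:fat} in Section \ref{S:fat}.

\section{Preliminaries}\label{S:pre}

Throughout, $S$ is a fixed closed smooth embedded self-shrinker. It is connected, by the avoidance principle. We write $\cF$ for the Gaussian area and
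\[
L=\Delta_S-\tfrac x2\cdot\nabla+|A_S|^2+\tfrac12
\]
for the Jacobi operator. It is self-adjoint for the Gaussian measure, which we use in all $L^2$ norms on $S$. The index $I$ counts the positive eigenvalues of $L$. The largest eigenvalue is $\Lambda\ge1$, with unit eigenfunction $\psi>0$.

\subsection{Translators and their blow-downs}
From now on, a \textbf{translator} is an integral $n$-varifold of finite entropy that is stationary for $\cI$. We use the same letter for its support. It is \textbf{minimizing} if it is the boundary of a set and minimizes $\cI$ under compactly supported perturbations. Put
\[
K_\epsilon(\Sigma)=\{(\epsilon x,-\epsilon^2z):(x,z)\in\Sigma\}\subset\RR^n_x\times\RR_t,\qquad P_\lambda(x,t)=(\lambda x,\lambda^2t).
\]
Thus $P_\lambda K_\epsilon(\Sigma)=K_{\lambda\epsilon}(\Sigma)$. The set $K_\epsilon(\Sigma)$ is the trace on $\{z=0\}$ of the Brakke flow $\epsilon\Sigma+(t/\epsilon)\partial_z$, which is unit regular by Allard's theorem. The next lemma combines \cite[Section 8]{Ilm} and \cite[Lemma 2.3, Corollary 2.4]{SW} with the local regularity theory of \cite{Wh05,ScW}.

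\begin{Lem}\label{L:blow}
Let $\Sigma_j$ be translators of uniformly bounded entropy, and let $\epsilon_j\to0$. Along a subsequence, the flows $\epsilon_j\Sigma_j+(t/\epsilon_j)\partial_z$ converge to $\mu_t\times\RR$, where the \textbf{blow-down} $\mu$ is a unit regular integral Brakke flow in $\RR^n$.
\begin{enumerate}[(i)]
\item Limit points of $K_{\epsilon_j}(\Sigma_j)$ lie in the spacetime support of $\mu$. Near points where $\mu$ is smooth with multiplicity one, these sets converge smoothly and with multiplicity one.
\item If $\mu$ agrees on a time interval with a closed smooth flow of multiplicity one, it continues to do so as long as that flow exists.
\item If $\Sigma_j=\Sigma$ for all $j$, then $\mu_t=\sqrt{-t}\,\Gamma$ for $t<0$. Here $\Gamma$ is a self-shrinking varifold, and $\cF[\Gamma]$ equals the entropy of $\Sigma$.
\end{enumerate}
\end{Lem}

We use the maximum principle for stationary varifolds \cite{SoW,Wh10} in the following form. If $f\in C^2$ and $f|_\Sigma$ has a local minimum at a point where $Df\ne0$, then at that point
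\begin{equation}\label{E:mp}
\operatorname{tr}_{(Df)^\perp}D^2f+\partial_zf\ge0 .
\end{equation}
In particular, $z-|x|^2$ has no local minimum on $\Sigma$. Suppose that $\Sigma\cap\{z\le z_1\}$ is compact and the slice $\Sigma\cap\{z=z_1\}$ is connected. It follows that $\Sigma\cap\{z\le z_1\}$ is connected and that
\begin{equation}\label{E:parab}
|x|^2+z_1-z\le\max_{\Sigma\cap\{z=z_1\}}|x|^2\quad\text{on }\Sigma\cap\{z\le z_1\}.
\end{equation}

\subsection{Simple ends}
Given a reference height $R$, put $\tau=\log(R/z)$. All $C^m$ norms of graph functions are taken in the variables $(q,\tau)$, so they do not depend on $R$.

Put $y=x/\sqrt z$, $\sigma=z^{-1/2}$ and $Z=\partial_\tau+\frac12y\cdot D_y$. By the chain rule, a regular level set of $V(y,\tau)$ is a translator exactly when
\[
ZV=\Delta V+\sigma^2(Z^2+Z)V-\frac{D^2V(DV,DV)+2\sigma^2ZV\,DV\cdot DZV+\sigma^4(ZV)^2(Z^2+Z)V}{|DV|^2+\sigma^2(ZV)^2}
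\]
on it. Take $V$ to be the signed distance to $S$ minus $u$. The equation for $\ES[u]$ becomes
\begin{equation}\label{E:T}
\cT_\sigma u:=u_\tau-\cM(u)-\sigma^2\cQ=0,\qquad \cQ=(1+\sigma^2c_1)u_{\tau\tau}+c_2\cdot\nabla u_\tau+c_3\cdot\nabla^2u+c_4 .
\end{equation}
Here $u_\tau=\cM(u)$ is the rescaled mean curvature flow, $\cM$ has linearization $L$, and the $c_i$ are smooth functions of $(q,\sigma^2,u,\nabla u,u_\tau)$. Put
\[
J_\sigma u=(u,\nabla u,\nabla^2u,u_\tau,\sigma\nabla u_\tau,\sigma^2u_{\tau\tau}).
\]
Then, for a smooth function $\cR$,
\begin{equation}\label{E:R}
\cT_\sigma u=(\partial_\tau-L-\sigma^2\partial_\tau^2)u-\cR(q,\sigma,J_\sigma u),\qquad \cR(q,0,0)=0,\quad D_J\cR(q,0,0)=0.
\end{equation}

\begin{Def}\label{D:end}
A \textbf{simple end} is a solution $u$ of \eqref{E:T} on $\{z\ge z_0\}$ whose $C^2$ norm on $\{z\ge z_1\}$ tends to $0$ as $z_1\to\infty$. A translator \textbf{has the end $u$} if, outside a compact set, it is $\ES[f]$ with multiplicity one for a simple end $f$ equivalent to $u$.
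\end{Def}

If a solution is small in $C^2$, the associated rescaled flow in $\RR^{n+1}$ is locally a small graph over $S\times\RR$. Interior parabolic estimates then bound all derivatives of $u$ near infinity; compare \cite[Lemma 3.2]{SW}. By interpolation, such a solution is simple once it tends to $0$ uniformly, and then all its derivatives tend to $0$. By Lemma \ref{L:blow}(iii), every translator with a simple end has entropy $\cF[S]$.

We quote the existence theorem of Sun and Wang, whose proof adapts an argument of Chan \cite{Chan}.

\begin{Thm}[{\cite[Theorem 4.1 and Lemma 2.5]{SW}}]\label{T:SW}
For every simple end $u$ there is a minimizing translator with the end $u$.
\end{Thm}

The next lemma is a linear form of \cite[Lemma 3.30]{SW}, proved with the same barriers.

\begin{Lem}\label{L:barrier}
There are $\delta_1,z_*,C>0$ such that the following hold for simple ends $u,u'$.
\begin{enumerate}[(i)]
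\item If $u-u'=O(z^{-\Lambda-\eta})$ for some $\eta>0$, then $u$ and $u'$ are equivalent.
\item If they are equivalent and have $C^2$ norm at most $\delta_1$ on $\{z\ge z_1\}$, where $z_1\ge z_*$, then
\[
|u-u'|\le Ce^{-(z-z_1)/2}\sup\nolimits_{\{z=z_1\}}|u-u'|\quad\text{on }\{z\ge z_1\}.
\]
\end{enumerate}
\end{Lem}
\begin{proof}
By \eqref{E:R}, $u-u'$ is annihilated by an elliptic operator $\cP=\partial_\tau-L-\sigma^2\partial_\tau^2-E\cdot J_\sigma$ with $|E|\le C(\sigma+|J_\sigma u|+|J_\sigma u'|)$. Since $\partial_\tau=-z\partial_z$, for large $z$ we have
\begin{align*}
\cP(e^{-z/2}\psi)&\ge(z/4-\Lambda-Cz|E|)\,e^{-z/2}\psi,\\
\cP(z^{-\gamma}\psi)&\ge\big(\gamma-\Lambda-C_\gamma(\sigma^2+|E|)\big)z^{-\gamma}\psi .
\end{align*}
For $\gamma=\Lambda+1$, both functions are positive strict supersolutions if $\delta_1$ and $1/z_*$ are small. To prove (ii), compare $\pm(u-u')$ with a multiple of $e^{-z/2}\psi$ plus $sz^{-\gamma}\psi$, and let $s\searrow0$. For (i), do the same with $\gamma=\Lambda+\eta/2$, starting at a height above which $E$ is small enough.
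\end{proof}

\section{Moduli Space of Simple Translating Ends}\label{S:ends}

\subsection{Uniqueness of the tangent flow}
In this subsection $\tau=-\log z$, and $\cF[\phi]$ is the Gaussian area of the graph of $\phi$ over $S$. The \L ojasiewicz--Simon inequality \cite{Sim,Sch} gives $\theta\in(0,\frac12]$ such that
\begin{equation}\label{E:LS}
|\cF[\phi]-\cF[S]|^{1-\theta}\le C\|\cM(\phi)\|_{L^2}
\end{equation}
whenever $\phi$ is small in $C^{2,1/2}(S)$. If $S$ is integrable, one can take $\theta=\frac12$; see \cite[Chapter 3]{Sim96}.

\begin{Lem}\label{L:length}
Let $u$ solve \eqref{E:T} for $\tau_1\le\tau\le\tau_2\le0$, with small $C^3$ norm. For a suitable constant $C_1$, the function $g(\tau)=\cF[u(\cdot,\tau)]-\cF[S]-C_1e^{2\tau}$ satisfies
\[
-g'\ge c|g|^{2-2\theta},\qquad \|u(\cdot,\tau_2)-u(\cdot,\tau_1)\|_{L^2}\le C\big(|g(\tau_1)|^\theta+|g(\tau_2)|^\theta\big).
\]
\end{Lem}
\begin{proof}
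We have $u_\tau=\cM(u)+O(e^\tau)$, and $-\cM$ is the gradient of $\cF$ up to a weight comparable to $1$. Put $m=\|\cM(u)\|_{L^2}+e^\tau$. If $C_1$ is large, then $-g'\ge cm^2$. Since $\theta\le\frac12$, \eqref{E:LS} gives $|g|^{1-\theta}\le Cm$, which proves the first inequality. Moreover, $g$ vanishes at most once, and elsewhere
\[
-\big(\operatorname{sgn}(g)|g|^\theta\big)'\ge cm\ge c'\|u_\tau\|_{L^2}.
\]
Integration proves the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:unique}]
By Lemma \ref{L:blow}(iii), every tangent flow $\Gamma\times\RR$ has $\cF[\Gamma]=\cF[S]$. Fix a closed tubular neighbourhood $U$ of $S$ and a small $\delta>0$. Call $\tau$ \emph{good} if, near the height $e^{-\tau}$, the part of $\Sigma$ with $x/\sqrt z\in U$ is a smooth multiplicity one graph $\ES[u]$ of $C^3$ norm less than $\delta$. The good times form an open set.

By hypothesis and Lemma \ref{L:blow}(i), there are good times $\tau_j\to-\infty$ with $u(\cdot,\tau_j+\cdot)\to0$ smoothly on compact intervals. Suppose that there are arbitrarily negative bad times, and let $\tau_j'$ be the first bad time after $\tau_j$. Then $\tau_j'\to-\infty$ and $\tau_j'-\tau_j\to\infty$.

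Take a blow-down $\Gamma$ with $\epsilon_j=e^{\tau_j'/2}$. In the interior of $U$ it is the multiplicity one graph of a small function $\phi$ with $\cM(\phi)=0$. By \eqref{E:LS}, $\cF[\phi]=\cF[S]=\cF[\Gamma]$, so this graph is all of $\Gamma$. Thus $g(\tau_j)\to0$ and $g(\tau_j'-1)\to0$, and Lemma \ref{L:length} gives $\phi=0$. By Lemma \ref{L:blow}(i), $\tau_j'$ is then good for large $j$, a contradiction.

Hence, for every small $\delta$, all sufficiently negative times are good. Every $\Gamma$ therefore contains $S$, and equals $S$ because $\cF[\Gamma]=\cF[S]$.

Next let $(x_j,z_j)\in\Sigma$ tend to infinity, and put $\epsilon_j^{-2}=|x_j|^2+|z_j|$. Any limit point of $(\epsilon_jx_j,-\epsilon_j^2z_j)$ is a nonzero point in the spacetime support of $\{\sqrt{-t}\,S\}$. So $z_j\to+\infty$ and $x_j/\sqrt{z_j}\in U$ for large $j$. Thus $\Sigma$ is a simple end outside a compact set.

Finally, let $S$ be integrable and let $u$ be a simple end. Then $g\to0$ at $-\infty$ and $-g'\ge c|g|$, so $|g|\le Ce^{c\tau}$. Lemma \ref{L:length} and interpolation show that $u$ decays polynomially in $z$.
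\end{proof}

\subsection{Weighted estimates}
Let $Q=S\times(-\infty,0]$, and fix an integer $k>n/2+3$. Fix a cutoff function $\chi\ge0$ with $\chi=1$ for $\tau\le-1$ and $\chi=0$ for $\tau\ge-\frac12$. For $1<R\le\infty$, let $\cT^R$ and $J^R$ denote $\cT_\sigma$ and $J_\sigma$ with
\[
\sigma=R^{-1/2}e^{\tau/2}\chi(\tau).
\]
Thus $\cT^\infty v=0$ is the rescaled mean curvature flow, while $\cT^Ru=0$ is the translator equation for $z\ge eR$. The cutoff makes the equation parabolic near $\tau=0$. Put
\[
\|f\|_\gamma=\|e^{-\gamma\tau}f\|_{H^k(Q)},\qquad \|f\|_{\ul}=\sup_{s\le0}\|f\|_{H^k(S\times[s-1,s])}.
\]
Let $\Pi_\gamma$ be the projection onto the eigenspaces of $L$ with eigenvalue greater than $\gamma$.

\begin{Lem}\label{L:linear}
Suppose that $\gamma$ is not an eigenvalue of $L$. For all large $R\le\infty$, the map
\[
\xi\mapsto\big((\partial_\tau-L-\sigma^2\partial_\tau^2)\xi,\ \Pi_\gamma\xi(\cdot,0)\big)
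\]
is an isomorphism from $\{\|J^R\xi\|_\gamma<\infty\}$ onto $\{\|f\|_\gamma<\infty\}\times\operatorname{ran}\Pi_\gamma$. Its inverse is bounded independently of $R$.
\end{Lem}
\begin{proof}
Write $\xi=e^{\gamma\tau}w$. Up to terms of operator norm $O(1/R)$, it suffices to treat, without weight,
\[
\cP=\partial_\tau+\cA-\varrho\,\partial_\tau^2,\qquad \cA=\gamma-L,\qquad \varrho=\sigma^2 .
\]
Since $\varrho(0)=0$, integration by parts gives, in $L^2(Q)$,
\begin{align*}
\|\cP w\|^2={}&\|w_\tau\|^2+\|\cA w\|^2+\|\varrho w_{\tau\tau}\|^2+2\langle\varrho\,\cA w_\tau,w_\tau\rangle\\
&+\langle\varrho'w_\tau,w_\tau+2\cA w\rangle+\langle\cA w(0),w(0)\rangle_{L^2(S)} .
\end{align*}
Now $\cA\colon H^2(S)\to L^2(S)$ is invertible, $\langle\cA\phi,\phi\rangle\ge\|\nabla\phi\|^2-C\|\phi\|^2$, and $\varrho,\varrho'$ are small. Hence
\begin{equation}\label{E:energy}
\|J_{\sqrt\varrho}\,w\|\le C\big(\|\cP w\|+|\Pi_\gamma w(0)|\big).
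\end{equation}
This proves injectivity.

For surjectivity, extend the right side $f$ to $H^k(S\times\RR)$ and extend $\sigma$ by zero. Take $\varrho=\eta+r\sigma^2$, with $\eta>0$ small and $r\in[0,1]$. On $S\times\RR$, \eqref{E:energy} holds without the boundary term, uniformly in $\eta$ and $r$. For $r=0$, the operator $\cP\colon H^2\to L^2$ is invertible by the Fourier transform in $\tau$. By the continuity method it is invertible for $r=1$, and $w=\cP^{-1}f$ lies in $H^{k+2}$.

Apply \eqref{E:energy} to $|\cA|^{i/2}\partial_\tau^jw$ for $i+j\le k$. The commutators are multiples of $\varrho^{(l)}|\cA|^{i/2}\partial_\tau^{j+2-l}w$ with $1\le l\le j$. They have coefficients $O(1/R)$ and can be absorbed. Thus $\|J^Rw\|_{H^k}\le C\|f\|_{H^k}$, and we may let $\eta\to0$.

To prescribe $\Pi_\gamma w(0)=p$, restrict $w$ to $Q$ and add $e^{-\tau\cA}(p-\Pi_\gamma w(0))$, which decays at $-\infty$. This creates an error of relative size $O(1/R)$, which a Neumann series removes.
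\end{proof}

\begin{Prop}\label{P:shadow}
Suppose that $\gamma$ is not an eigenvalue of $L$. There are $\delta_\gamma,C_\gamma>0$ such that the following hold for all large $R\le\infty$.
\begin{enumerate}[(i)]
\item If $\|J^Ru\|_\ul,\|J^Ru'\|_\ul\le2\delta_\gamma$ and $\|J^R(u-u')\|_\gamma<\infty$, then
\[
\|J^R(u-u')\|_\gamma\le C_\gamma\big(\|\cT^Ru-\cT^Ru'\|_\gamma+|\Pi_\gamma(u-u')(0)|\big).
\]
\item Let $\gamma>0$, $\|J^Rw\|_\ul\le\delta_\gamma$ and $p\in\operatorname{ran}\Pi_\gamma$. If $\|\cT^Rw\|_\gamma+|p|$ is below a constant depending on $\gamma$, there is a solution of $\cT^Ru=0$ with
\[
\Pi_\gamma(u-w)(0)=p,\qquad\|J^R(u-w)\|_\gamma\le C_\gamma\big(\|\cT^Rw\|_\gamma+|p|\big).
\]
It depends continuously, in $C^3_{loc}$, on $p$ and on $w\in C^\infty_{loc}$.
\end{enumerate}
\end{Prop}
\begin{proof}
By \eqref{E:R} and the Sobolev product and composition estimates,
\[
\|\cR(\cdot,\sigma,J^Ru)-\cR(\cdot,\sigma,J^Ru')\|_\gamma\le C(\delta_\gamma+R^{-1/2})\|J^R(u-u')\|_\gamma .
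\]
Together with Lemma \ref{L:linear}, this gives (i). For $\gamma>0$ we have $\|\cdot\|_\ul\le C\|\cdot\|_\gamma$, so the contraction principle gives the solution in (ii). For convergent data the differences $u-w$ are bounded, and by (i) every weak limit is the solution for the limiting data. This proves continuity.
\end{proof}

\subsection{Proof of Theorem \ref{T:ends}}\label{S:moduli}
Fix $\gamma_0\in(0,\frac12)$ smaller than every positive eigenvalue of $L$. Fix $\delta>0$ much smaller than $\delta_1$ and than the constants $\delta_\gamma$ for the three weights used in this subsection. Define
\[
\cW=\{v\in C^\infty(Q):\ \cT^\infty v=0,\ \|v\|_{C^{k+2}}<\delta,\ v(\cdot,\tau)\to0\text{ as }\tau\to-\infty\},
\]
with the $C^\infty_{loc}$ topology. By Proposition \ref{P:shadow}(i) with a small negative weight, each $v\in\cW$ is determined by the unstable and neutral components of $v(\cdot,0)$. By parabolic regularity, a solution of $\cT^\infty v=0$ that tends to $0$ belongs to $\cW$ once $\|J^\infty v\|_\ul$ is small enough.

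\textbf{Step 1: construction.} For $v\in\cW$, \eqref{E:T} gives $\|\cT^Rv\|_{\gamma_0}\le C/R$. Let $u_{v,R}$ be the solution given by Proposition \ref{P:shadow}(ii) with $w=v$ and $p=0$, so that
\begin{equation}\label{E:uv}
\Pi_{\gamma_0}(u_{v,R}-v)(0)=0,\qquad\|J^R(u_{v,R}-v)\|_{\gamma_0}\le C/R .
\end{equation}
It is a simple end on $\{z\ge eR\}$ with $C^3$ norm at most $\delta_1/2$. It depends continuously on $v$ and satisfies (i).

\textbf{Step 2: injectivity.} Suppose that $u_{v,R}$ and $u_{v',R}$ are equivalent. By interpolation, all derivatives of their difference are $O(e^{-z/4})$. Since $\Pi_{\Lambda+1}=0$, Proposition \ref{P:shadow}(i) with weight $\Lambda+1$ shows that $u_{v,R}=u_{v',R}$. By \eqref{E:uv}, $\|J^\infty(v-v')\|_{\gamma_0}<\infty$ and $\Pi_{\gamma_0}(v-v')(0)=0$. Proposition \ref{P:shadow}(i), with $R=\infty$, now gives $v=v'$.

\textbf{Step 3: exhaustion.} Let $w$ be a simple end, written in the variable $\tau=\log(R/z)$. As $R\to\infty$ we have $\|w\|_{C^{k+2}(Q)}\to0$. The function $\cT^Rw$ is supported in $-1\le\tau\le0$ and is $O(1/R)$ in $C^k$. So there is a solution of $\cT^Ru=0$ with $\|J^R(u-w)\|_{\Lambda+1}\le C/R$. By Lemma \ref{L:barrier}(i), $u$ is equivalent to $w$.

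We also have $\|\cT^\infty w\|_{\gamma_0}\le C/R$. So there is a solution of $\cT^\infty v=0$ with
\[
\Pi_{\gamma_0}(v-w)(0)=\Pi_{\gamma_0}(u-w)(0),\qquad\|J^\infty(v-w)\|_{\gamma_0}\le C/R .
\]
For large $R$ it lies in $\cW$. Since $v$ and $w$ are bounded in $C^{k+2}$, $\sigma=O(e^{\tau/2})$ and $\gamma_0<\frac12$, the norm $\|J^R(v-w)\|_{\gamma_0}$ is finite as well. Therefore $\|J^R(u-u_{v,R})\|_{\gamma_0}<\infty$ and $\Pi_{\gamma_0}(u-u_{v,R})(0)=0$. Proposition \ref{P:shadow}(i) gives $u=u_{v,R}$. \qed

\section{Smooth Complete Translators}\label{S:complete}

This section proves the following criterion and derives Theorem \ref{T:main} from it.

\begin{Thm}\label{T:smooth}
For every $\kappa>0$ there is $R(\kappa)$ with the following property. Let $R\ge R(\kappa)$, and let $u$ be a simple end on $\{z\ge R/3\}$ with
\[
\|u\|_{C^3}\le\delta_1/2,\qquad\pm u_\tau\ge\kappa\ \text{ on }\{z=R\}.
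\]
Then exactly one translator $\Sigma$ has the end $u$. It is minimizing, smooth, and diffeomorphic to $D_\pm$. More precisely, $\Sigma\cap\{z\le R\}$ is diffeomorphic to $\overline{D_\pm}$ by a map that restricts to the graph projection onto $S$ on the boundary.
\end{Thm}

\subsection{Uniform control of the ends}
The next lemma follows the blow-down argument in \cite[Section 4]{SW}, but it applies to every translator with the given end.

\begin{Lem}\label{L:confine}
There is $z_{**}$ with the following property. Let $z_0\ge z_{**}$, and let $u$ be a simple end on $\{z\ge z_0\}$ with $\|u\|_{C^3}\le\delta_1/2$. If $\Sigma$ has the end $u$, then $\Sigma\cap\{z\ge2z_0\}=\ES[f]$ with
\[
\|f\|_{C^2}\le\delta_1,\qquad|f-u|\le Ce^{-(z-2z_0)/2}.
\]
\end{Lem}
\begin{proof}
Let $\rho$ be the infimum of the heights above which $\Sigma$ is a multiplicity one graph of $C^2$ norm at most $\delta_1$. By Lemma \ref{L:barrier}(ii), it suffices to show that $\rho\le2z_0$.

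Otherwise there are $\Sigma_j=\ES[f_j]$ on $\{z\ge\rho_j\}$ and ends $u_j$ with $\rho_j>2z_{0,j}\to\infty$. Put $\tau=\log(\rho_j/z)$. Along a subsequence, $u_j$ converges in $C^2_{loc}$ on $\{\tau<\log2\}$ to a rescaled flow $v$ with $\|v\|_{C^2}\le\delta_1/2$. By Lemma \ref{L:barrier}(ii), also $f_j\to v$ on $\{\tau<0\}$.

The blow-down with $\epsilon_j=\rho_j^{-1/2}$ is therefore the flow of $v$ for $\tau<0$, and by Lemma \ref{L:blow}(ii) for $\tau<\log2$. By \eqref{E:parab}, the rescaled slices stay in a fixed compact set. Lemma \ref{L:blow}(i) now shows that, for large $j$, $\Sigma_j$ is a graph of $C^2$ norm less than $\delta_1$ for $|\tau|\le\frac12$. This contradicts the definition of $\rho_j$.
\end{proof}

\begin{Cor}\label{C:compact}
Let $u_j\to u$ in $C^2_{loc}$ be simple ends as in Lemma \ref{L:confine}, with the same $z_0$, and let $\Sigma_j$ be minimizing translators with the ends $u_j$. Then a subsequence converges to a minimizing translator with the end $u$. The convergence is smooth near regular points of the limit.
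\end{Cor}
\begin{proof}
Use the compactness of minimizing boundaries and Allard's theorem. The estimates of Lemma \ref{L:confine} and \eqref{E:parab} pass to the limit and identify its end.
\end{proof}

\subsection{An avoidance principle for nearby speeds}
Given $A_0\ge1$ and $T>0$, put
\[
A(t)=A_0e^{t+1},\qquad N=10^3A(T),\qquad B(t)=N^2e^{N(t+1)},
\]
\[
\Psi(x_1,t_1,x_2,t_2)=A(t_2)|x_1-x_2|^2+B(t_2)(t_1-t_2)^2 .
\]
The large, rapidly growing weight $B$ will absorb the error caused by the difference of the speeds.

\begin{Lem}\label{L:avoid}
Let $\Sigma_1,\Sigma_2$ be translators and $0<h\le\frac1{10}$. Let $\epsilon_2=\epsilon$ and $\epsilon_1$ satisfy
\[
\epsilon^2B(T)\le10^{-3},\qquad|\epsilon_1-\epsilon|\le h\epsilon .
\]
Then the restriction of $\Psi$ to $K_{\epsilon_1}(\Sigma_1)\times K_{\epsilon_2}(\Sigma_2)$ has no local minimum at which $\Psi=h^2$ and $-1\le t_2\le T$.
\end{Lem}
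\begin{proof}
Suppose there is one. At that point write $x_1-x_2=\xi=|\xi|e$ with $|e|=1$, and put
\[
\zeta=t_1-t_2,\qquad\alpha=A|\xi|^2,\qquad\beta=B\zeta^2,\qquad G=\alpha+N\beta .
\]
Then $\alpha+\beta=h^2\le G\le Nh^2$ and $\Psi_{t_1}+\Psi_{t_2}=G$.

\textbf{Step 1: the normals.} The vectors
\begin{align*}
p_1&=(D_{x_1}\Psi,\epsilon_1\Psi_{t_1})=(2A\xi,\,2\epsilon_1B\zeta),\\
p_2&=-(D_{x_2}\Psi,\epsilon_2\Psi_{t_2})=(2A\xi,\,\epsilon(2B\zeta-G))
\end{align*}
satisfy $|p_1|^2=4A\alpha+4\epsilon_1^2B\beta\ge\epsilon^2Bh^2$ and $|p_1-p_2|\le2h\epsilon\sqrt{B\beta}+\epsilon G$. Since $\sqrt B\ge N$,
\[
\frac{|p_1-p_2|}{|p_1|}\le2\sqrt\beta+\frac G{hN}\le3h<1 .
\]
In particular, both vectors are nonzero. Write $p_i/|p_i|=(\cos\vartheta_i\,e,\sin\vartheta_i)$. The distance $d$ between these unit vectors is at most $2|p_1-p_2|/|p_1|$, so
\begin{equation}\label{E:angle}
d^2\le32\beta+\frac{8G^2}{h^2N^2}\le\frac{40\,G}N .
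\end{equation}

\textbf{Step 2: the second order inequality.} Let $e_1,\dots,e_{n-1}$ be an orthonormal basis of $e^\perp\subset\RR^n$. For $i=1,2$, put
\[
w^i_l=(e_l,0)\quad(l<n),\qquad w_n^i=(-\sin\vartheta_i\,e,\ \epsilon_i\cos\vartheta_i).
\]
Apply the theorem on sums \cite[Theorem 3.2]{CIL} to the zero functions on the two closed sets $K_{\epsilon_i}(\Sigma_i)$. For each $\eta>0$ it gives symmetric matrices $X_1,X_2$ with
\[
X_1\oplus X_2\le D^2\Psi+\eta(D^2\Psi)^2 .
\]
Moreover, $(D_{(x_i,t_i)}\Psi,X_i)$ is a limit of first and second derivatives of functions at local minima on $K_{\epsilon_i}(\Sigma_i)$.

As $p_i\ne0$, inequality \eqref{E:mp} passes to this limit. In the coordinates $(x,t)$ it reads $\sum_lX_i(w^i_l,w^i_l)\ge\Psi_{t_i}$. Add the two inequalities and let $\eta\to0$. Since $\Psi$ is constant in the direction $(w^1_l,w^2_l)$ for $l<n$, we obtain
\begin{equation}\label{E:second}
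G\le D^2\Psi(w,w),\qquad w=(w^1_n,w^2_n).
\end{equation}

\textbf{Step 3: the contradiction.} The derivatives of $\xi,\zeta,t_2$ in the direction $w$ satisfy
\[
|\dot\xi|\le d,\qquad|\dot\zeta|\le\epsilon(h+d),\qquad|\dot t_2|\le\epsilon .
\]
Using $A'=A$, $B'=NB$, the Cauchy--Schwarz inequality and \eqref{E:angle}, we find
\begin{align*}
D^2\Psi(w,w)&=2A|\dot\xi|^2+2B\dot\zeta^2+4\dot t_2(A\,\xi\cdot\dot\xi+NB\zeta\dot\zeta)+\dot t_2^2(\alpha+N^2\beta)\\
&\le4Ad^2+8\epsilon^2B(h^2+d^2)+3\epsilon^2NG\\
&\le(0.16+0.01+0.003)\,G .
\end{align*}
This contradicts \eqref{E:second}.
\end{proof}

\subsection{Proof of Theorem \ref{T:smooth}}
Take $R_j\to\infty$ and ends $u_j$ as in the statement, with a fixed sign. Let $\Sigma_j$ be a minimizing translator with the end $u_j$, given by Theorem \ref{T:SW}. Let $\Sigma_j'$ be any translator with that end. It suffices to show that, along a subsequence, $\Sigma_j$ has the stated properties and $\Sigma'_j=\Sigma_j$.

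We drop the index $j$ and put
\[
\epsilon=R^{-1/2},\qquad K=K_\epsilon(\Sigma),\qquad K'=K_\epsilon(\Sigma'),\qquad K'_+=K'\cap\{t\ge-1\}.
\]
Here $\tau=\log(R/z)=-\log(-t)$. By Lemma \ref{L:confine}, for $\tau<\log\frac32$ the two translators are graphs of functions $f$ and $f'$. By Lemmas \ref{L:confine} and \ref{L:blow}, along a subsequence both converge smoothly to the same rescaled flow $v$. In particular,
\[
\omega:=\sup_S|f-f'|(\cdot,0)\to0 .
\]
There is $h_0\in(0,\frac1{10})$, independent of $j$, with $|f_\tau|\ge\kappa/2$ for $|\tau|\le3h_0$. By \eqref{E:parab}, the parts of $K$ and $K'$ in $\{t\ge-1\}$ lie in a fixed compact subset of some $\{t<T\}$. Note that, in the graphical range, $P_\lambda K$ is the graph of $f(\cdot,\tau+2\log\lambda)$.

\medskip\noindent\textbf{Claim 1.} \emph{There is $c>0$ such that, for large $j$,}
\[
\operatorname{dist}(P_\lambda K,K'_+)\ge c|\lambda-1|\quad\textit{whenever }\ 4\omega/\kappa<|\lambda-1|\le h_0 .
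\]

Write $h=|\lambda-1|$, and let $m(\lambda)$ be the minimum of $\Psi$ on $P_\lambda K\times K'_+$. It is a continuous function of $\lambda$. We will choose $A_0$ independently of $j$ and show that $m(\lambda)>h^2$ in the stated range. The claim then holds with $c=B(T)^{-1/2}$.

First let $h=h_0$. Let $K_\infty$ and $K'_\infty$ be the spacetime supports of the two blow-downs. At $t=-1$, the slices of $P_\lambda K_\infty$ and $K'_\infty$ are the graphs of $v(\cdot,2\log\lambda)$ and $v(\cdot,0)$, which are disjoint. By the avoidance principle for compact Brakke flows \cite[Section 10]{Ilm}, the two supports are disjoint for all $t\ge-1$. By Lemma \ref{L:blow}(i), $\operatorname{dist}(P_\lambda K,K'_+)$ is therefore bounded below independently of large $j$. So $m(1\pm h_0)>h_0^2$ if $A_0$ is large.

Next let $0<h\le h_0$. Suppose that $\Psi(P_\lambda X,X')\le h^2$ for some $X=(x,t)\in K$ and $X'=(x',-1)\in K'$. Then
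\[
|\lambda x-x'|\le hA_0^{-1/2},\qquad|\lambda^2t+1|\le h/N .
\]
Hence $\tau=-\log(-t)$ satisfies $h\le|\tau|\le3h$, and $|x/\sqrt{-t}-x'|\le ChA_0^{-1/2}$. Write $x/\sqrt{-t}=q+f(q,\tau)\nu_q$ and $x'=q'+f'(q',0)\nu_{q'}$. Then $|q-q'|$ and $|f(q,\tau)-f'(q',0)|$ are at most $ChA_0^{-1/2}$, and so
\[
\tfrac\kappa2h\le|f(q,\tau)-f(q,0)|\le ChA_0^{-1/2}+\omega .
\]
If $A_0$ is large, this forces $h\le4\omega/\kappa$.

Fix such an $A_0$, and take $j$ so large that $\epsilon^2B(T)\le10^{-3}$. Move $\lambda$ from $1\pm h_0$ towards $1$. If $m(\lambda)=h^2$ for some $h>4\omega/\kappa$, the previous paragraph shows that the minimum is attained with $t_2>-1$. It is then a local minimum on $K_{\lambda\epsilon}(\Sigma)\times K_\epsilon(\Sigma')$, contrary to Lemma \ref{L:avoid}. This proves Claim 1.

\medskip\noindent\textbf{Claim 2.} \emph{$\Sigma$ is smooth, and $\Sigma\cap\{z\le R\}$ is transverse to the vector field $Y=(x,2z)$.}

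Where $|\tau|\le3h_0$, transversality is the condition $f_\tau\ne0$. For the rest, apply Claim 1 with $\Sigma'=\Sigma$, so that $\omega=0$. In the original coordinates it gives $c_j>0$ with
\[
|(\lambda x,\lambda^2z)-X'|\ge c_j|\lambda-1|
\]
for all $(x,z),X'\in\Sigma\cap\{z\le R\}$ and $|\lambda-1|\le h_0$.

Let $\mathbf C$ be a tangent cone of $\Sigma$ at a point $X_0$ with $z<R$, and put $Y_0=Y(X_0)$. Blowing up at scales $r\to0$, with $\lambda=1+sr$, we obtain
\[
|X+sY_0-X'|\ge c_j|s|\qquad\text{for all }X,X'\in\mathbf C,\ s\in\RR .
\]
So $Y_0\ne0$, and $\mathbf C$ is contained in an entire Lipschitz graph over $Y_0^\perp$. Since $\mathbf C$ is a nontrivial boundary, it is the whole graph. Since it is area minimizing, it is a hyperplane by Moser's theorem \cite{Mos}. This hyperplane is transverse to $Y_0$, and $\Sigma$ is smooth at $X_0$ by De Giorgi's theorem. This proves Claim 2.

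\medskip\noindent\textbf{Claim 3.} \emph{$\Sigma\cap\{z\le R\}$ is diffeomorphic to $\overline{D_\pm}$, as in the statement.}

The orbits of $Y$ in $\RR^{n+1}\setminus\{0\}$ form an $n$-sphere. Those in $\{z>0\}$ form an open hemisphere, which we identify with $\RR^n$ by $x/\sqrt z$. By Claim 2, the projection $\pi$ from the compact connected manifold $\Sigma\cap\{z\le R\}$ to this sphere is a local diffeomorphism. It maps the boundary diffeomorphically onto the graph $M$ of $f(\cdot,0)$. It maps a collar of the boundary to the outer side of $M$ if $f_\tau>0$, and to the inner side if $f_\tau<0$.

Attach the closure of the other side along $M$. The result is a closed connected manifold with a local homeomorphism to the sphere. As $n\ge2$, this map is a homeomorphism. So $\pi$ is a diffeomorphism onto the closure of one side of $M$. An isotopy along the normal lines carries $M$ to $S$, which proves Claim 3. Since $\Sigma\cap\{z\ge R\}$ is a product collar, $\Sigma$ is diffeomorphic to $D_\pm$.

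\medskip\noindent\textbf{Claim 4.} \emph{$\Sigma'=\Sigma$ for large $j$.}

For $4\omega/\kappa<h<h_0$, put $U_h=\bigcup_{|\lambda-1|<h}P_\lambda K$. By transversality, $U_h$ is a neighbourhood of each of its points with $t\ge-1$. Its closure is contained in $U_h\cup P_{1+h}K\cup P_{1-h}K$, and the last two sets miss $K'_+$ by Claim 1. So $U_h\cap K'_+$ is open and closed in the connected set $K'_+$.

This subset contains the slice of $K'$ at $t=-1$, because $|f_\tau|\ge\kappa/2$ and $\kappa h/2>\omega$. Hence $K'_+\subset U_h$ for all such $h$, and so
\begin{equation}\label{E:trap}
K'_+\subset\bigcup\nolimits_{|\lambda-1|\le4\omega/\kappa}P_\lambda K .
\end{equation}
At $\tau=\frac14$ this gives $|f-f'|\le C\omega/\kappa$. Apply Lemma \ref{L:barrier}(ii) with $z_1=e^{-1/4}R$ and evaluate at $z=R$. We get
\[
\omega\le C\kappa^{-1}e^{-R/10}\,\omega .
\]
Thus $\omega=0$ for large $j$. Now Lemma \ref{L:barrier}(ii) and \eqref{E:trap} show that $\Sigma'$ is supported in the smooth connected hypersurface $\Sigma$. It has multiplicity one on the end, so $\Sigma'=\Sigma$ by the constancy theorem. \qed

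\subsection{Proof of Theorem \ref{T:main}}
The range of $\Pi_{\gamma_0}$ has dimension $I$. For small $p$ in this space, \eqref{E:R} gives $\|\cT^\infty(e^{\tau L}p)\|_{\gamma_0}\le C|p|^2$. Proposition \ref{P:shadow} therefore yields a continuous family $v_p\in\cW$ with
\[
\Pi_{\gamma_0}v_p(0)=p,\qquad\|J^\infty(v_p-e^{\tau L}p)\|_{\gamma_0}\le C|p|^2 .
\]
Fix a small $r>0$, and let $p$ range over the ball $|p\mp r\psi|\le r^2$. Since $\psi>0$, there is $\kappa>0$ with $\pm\partial_\tau v_p(\cdot,-3)\ge2\kappa$ on this ball.

By \eqref{E:uv}, for one sufficiently large $R$ all the ends $u_{v_p,R}$ satisfy the hypotheses of Theorem \ref{T:smooth} at the height $e^3R$. Each is thus the end of exactly one translator $\Sigma_p$, which is smooth, minimizing, and diffeomorphic to $D_\pm$. It is a closed subset of $\RR^{n+1}$, hence properly embedded and complete. The $\Sigma_p$ are distinct by Theorem \ref{T:ends}(ii). They depend continuously on $p$, in $C^\infty_{loc}$, by Corollary \ref{C:compact} and uniqueness. \qed

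\section{Change of Topology and Fattening}\label{S:fat}

For a pl-simple end $w$ and $a\in\RR$, the deformation $\varpi(a)[w]$ is the unique equivalence class of ends $u$ with $z^\Lambda(u-w)\to a\psi$ as $z\to\infty$; see \cite[Section 3.5]{SW}. To prove Theorem \ref{T:fat}, we compare the topology for large positive and large negative $a$. This extends the argument used in \cite[Section 5]{SW} for the Angenent torus.

\begin{proof}[Proof of Theorem \ref{T:fat}]
By interpolation there is $\eta\in(0,\frac12]$ such that the derivatives of $w$ up to order $k+2$ are $O(z^{-\eta})$. Put $\gamma=\Lambda+\eta/2$ and $\tau=\log(R/z)$. For small $b$ and large $R$, \eqref{E:R} shows that $w^b=w+be^{\Lambda\tau}\psi$ satisfies
\[
\|\cT^Rw^b\|_\gamma\le C(b^2+R^{-\eta}).
\]
Proposition \ref{P:shadow}(ii) gives simple ends $u^b$ on $\{z\ge eR\}$, continuous in $b$, with
\[
\|J^R(u^b-w^b)\|_\gamma\le C(b^2+R^{-\eta}).
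\]
The end $u^b$ represents $\varpi(bR^\Lambda)[w]$.

Fix a small $b_0>0$. There is $\kappa>0$ such that, for all large $R$,
\[
\|u^b\|_{C^3}\le\delta_1/2\quad\text{for }|b|\le b_0,\qquad\pm\partial_\tau u^{\pm b_0}(\cdot,-3)\ge\kappa .
\]
Given $a$ with $|a|$ large, take $R=(|a|/b_0)^{1/\Lambda}$. Then (i) follows from Theorem \ref{T:smooth}.

For (ii), fix a large $R$. Suppose that for each $b\in[-b_0,b_0]$ there is only one minimizing translator $\Sigma_b$ with the end $u^b$, and that it is smooth. By Corollary \ref{C:compact}, $\Sigma_b$ depends continuously on $b$ in $C^\infty_{loc}$. By Lemma \ref{L:confine} and \eqref{E:parab}, all $\Sigma_b$ are graphs over $S$ above a fixed height, and below that height they lie in a fixed compact set.

The inclusion of a high slice induces a map $H_l(S)\to H_l(\Sigma_b)$, whose kernel is therefore independent of $b$. By Theorem \ref{T:smooth} at $b=\pm b_0$, the two maps $H_l(S)\to H_l(\overline{D_\pm})$ have the same kernel.

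For $1\le l\le n-2$, the Mayer--Vietoris sequence of $\Sp^n=\overline{D_-}\cup\overline{D_+}$ gives an isomorphism
\[
H_l(S)\cong H_l(\overline{D_-})\oplus H_l(\overline{D_+}).
\]
The two kernels are the two summands. Since they coincide, both vanish, and $S$ is a homology sphere. This proves the dichotomy in (ii). For $n\le6$, minimizing hypersurfaces in $\RR^{n+1}$ are smooth, so only fattening is possible.
\end{proof}

\end{document}
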